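# The transfer conjecture for the stable Bernstein center of inner forms of split groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Langlands–Shelstad endoscopic transfer commutes with the Fargues–Scholze action of the spectral Bernstein center, for every inner form of a split $p$-adic group with connected center. This is Haines' transfer conjecture for these groups. There is no restriction on $p$, on the depth, or on the Dynkin type. The proof constructs the transfer as a cohomological correspondence between multiplicative Hitchin stacks on the Fargues–Fontaine curve.

**Contents.** 1. Introduction. 2. Hitchin stacks on the Fargues–Fontaine curve. 3. Steinberg sections. 4. Local models for the endoscopic correspondence. 5. Fusion. 6. The global correspondence. 7. Moving off the singular locus. 8. Proof of the Main Theorem.

## 1. Introduction

According to the test function conjecture of Haines and Kottwitz, the bad reduction of a Shimura variety is governed by elements of the stable Bernstein center. For parahoric local models this is a theorem of Haines and Richarz [HR1, HR2]. To pass from there to automorphic $L$-functions, one has to transfer these elements to the endoscopic groups. Haines conjectured that the transfer is restriction along the map of $L$-groups [Hai, §6.2], cf. also [SS]. The work of Fargues and Scholze [FS] makes this an unconditional statement, which says that their parametrization is functorial for endoscopy. In this article we prove it for all inner forms of split groups with connected center.

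### 1.1. Formulation of the main result

Let $F/\mathbb Q_p$ be a finite extension with Weil group $W_F$. Let $G$ be a split reductive $F$-group with connected center. Every inner form of $G$ is of the form $G_b$ for a basic $b\in B(G)$. By [FS] and [Sch2], each irreducible smooth complex representation of $G_b(F)$ has a semisimple parameter $W_F\to\hat G$. The ring $\mathcal Z^{\rm spec}(G)$ of regular functions on semisimple parameters maps accordingly to the Bernstein center of $G_b(F)$.

Since $\hat G_{\rm der}$ is simply connected, every endoscopic datum is given by an element $\kappa\in\hat T$, the split group $H$ with $\hat H=Z_{\hat G}(\kappa)$, and the inclusion $\eta\colon\hat H\to\hat G$.

**Main Theorem.** *Let $(G_b,H,\eta)$ be as above.*

*i) If $f^H\in C_c^\infty(H(F))$ is a transfer of $f\in C_c^\infty(G_b(F))$, then $\eta^*(z)*f^H$ is a transfer of $z*f$, for every $z\in\mathcal Z^{\rm spec}(G)$.*

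*ii) Let $\Theta_H$ be a stable virtual character of $H(F)$ whose constituents all have parameter $\varphi_H$. Then every constituent of its transfer to $G_b(F)$ has parameter $\eta\circ\varphi_H$.*

Part i) applies to the functions $z(\varphi)=\mathrm{tr}(\varphi(\tau)\mid V)$ of the test function conjecture, with $f$ the unit of any level subgroup. The theorem covers $\mathrm{GSp}_{2n}$, $\mathrm{GSpin}_{2n+1}$, the adjoint groups of types $E_6,E_7$, and $G_2,F_4,E_8$. It includes the primes dividing the order of the Weyl group. We do not treat outer forms, disconnected centers, or twisted endoscopy.

The case $\kappa=1$ is a theorem of Hansen [Han], building on [HKW] and on Fu's stability theorem [Fu]. Kazhdan and Varshavsky [KV] proved that elliptic Fargues–Scholze packets admit an endoscopic decomposition; the identification of the parameters is what we add. For unitary and special orthogonal groups, results of this type follow from the comparison with the classical correspondence, cf. [BHN, DHKZ]. For tame supercuspidal representations see [CF].

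### 1.2. Other results

The Main Theorem rests on two geometric results. Let $\mathcal H$ be the cohomology of the spaces of local shtukas from $\mathcal E_b$ to itself. Let $\mathcal U$ be the cohomology of their generically regular semisimple part. Let $\mathcal K$ be the cohomology of the stacks of $H$-bundles with a meromorphic automorphism. See §2 for the definitions.

**Theorem A** (cf. Theorem 6.1). *For legs which are minuscule for $H$, there are natural maps $\mathcal U\to\mathcal K$. They commute with creation and annihilation of legs up to explicit Laurent polynomials on $\hat T$. Without legs, they induce the Langlands–Shelstad transfer of elliptic orbital integrals.*

The sheaves $\mathcal U$ are not locally constant in the legs, so excursion operators do not act on them. The second result removes this difficulty. It uses a harmless hypothesis, stated in §7.

**Theorem B** (cf. Theorem 7.3). *After multiplication by a Laurent polynomial which does not vanish at $\kappa$, these maps extend to maps $\mathcal H\to\mathcal K$.*

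The setting is modeled on the work of Ngô [Ngô], Frenkel–Ngô [FN] and Wang [Wan] over algebraic curves. Higgs bundles on the Fargues–Fontaine curve appear in [Fon]. Our correspondence is an analogue of Yun's endoscopic correspondence [Yun], and the dimension estimate behind it is close to [BKV]. The counting argument in Proposition 7.2 is in the spirit of [Fu].

### 1.3. Overview

In §2 we define the sheaves $\mathcal H,\mathcal U,\mathcal K$. In §3 we match regular conjugacy classes by means of Steinberg sections. The correspondence is constructed on a local model in §4, its behavior under fusion is computed in §5, and it is globalized in §6. Theorem B is proved in §7 and the Main Theorem in §8.

### 1.4. Conventions

Until §8.3 we assume that $G_{\rm der}$ is simply connected, that $H$ is elliptic, and that $\kappa$ has finite order. Then roots and coroots are primitive.

Write $T$ for the common maximal torus, $X_*=X_*(T)$, and $Q\subset X_*$ for the coroot lattice. Let $R\supset R_H$ be the root systems, $W\supset W_H$ the Weyl groups, and $R'=R\setminus R_H$. Put
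$$\delta=\prod_{\alpha\in R}(1-\alpha),\qquad \delta_H=\prod_{\alpha\in R_H}(1-\alpha),\qquad n^+=\max(n,0).$$

All v-stacks live over a fixed algebraically closed perfectoid field over $\bar{\mathbb F}_p$. "Smooth" means cohomologically smooth. We use [Sch1, GHW] for the six functors, and put $\mathrm{Div}^I=(\mathrm{Div}^1)^I$ and $\langle n\rangle=[n](n/2)$. As in geometric Satake, the commutativity constraint is modified so that these shifts produce no signs.

The coefficient field is a residue field $\Lambda\simeq\bar{\mathbb F}_\ell$ of $\bar{\mathbb Z}\subset\mathbb C$, with $\ell$ large. Each application of our arguments uses finitely many representations of the dual groups, and finitely many identities between them, all independent of $\ell$. We assume that these representations stay semisimple with the same homomorphisms, and that the identities reduce modulo $\ell$. We also assume that $\ell$ is prime to $|W|$ and to the pro-orders of the compact groups that occur.

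A sheaf on $\mathrm{Div}^I$ is *lisse* if it comes from a smooth representation of $W_F^I$. Maps of lisse sheaves are equivariant maps [FS, IV.7]. We use the following consequence of purity.

**(E)** A map from any sheaf to a lisse sheaf, defined where certain legs or disc coordinates are distinct, extends uniquely over the locus where they coincide.

## 2. Hitchin stacks on the Fargues–Fontaine curve

### 2.1. Three systems of sheaves

Let $\mathcal M_I^G$ be the stack of triples $(\underline x,\mathcal E,\gamma)$. Here $\underline x\in\mathrm{Div}^I$, $\mathcal E$ is a $G$-bundle on the curve, and $\gamma$ is an automorphism of $\mathcal E$ away from $\underline x$, meromorphic along $\underline x$. Each $V\in\mathrm{Rep}(\hat G^I)$ gives a Satake sheaf $\mathcal S_V$ on $\mathcal M^G_I$.

Let $\mathrm{Sht}_I$ be the fiber of $\mathcal M_I^G$ over $\mathcal E_b$. A superscript $\heartsuit$ denotes the open locus where $\delta(\gamma)$ is fiberwise non-zero. Writing $\pi$ for the projections to $\mathrm{Div}^I$, put
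$$\mathcal H_V=R^0\pi_!(\mathcal S_V|_{\mathrm{Sht}_I}),\qquad \mathcal U_V=R^0\pi_!(\mathcal S_V|_{\mathrm{Sht}_I^\heartsuit}),\qquad \mathcal K_{V'}=R^0\pi_!(\mathcal S_{V'}|_{\mathcal M_I^H}),$$
where $V'\in\mathrm{Rep}(\hat H^I)$. All three are functorial in the representation and compatible with fusion. Thus an invariant vector creates legs, and an invariant linear form annihilates them.

By base change, $\mathcal H_V$ is the degree $0$ stalk at $\mathcal E_b$ of the Hecke transform of the regular representation. Likewise
$$\mathcal K_{V'}=H^0_c\big(\mathrm{Bun}_H,\mathrm{diag}^*T_{V'\boxtimes1}\,\mathrm{diag}_!\Lambda\big).$$
Hence $\mathcal H_V$ and $\mathcal K_{V'}$ are lisse [FS, IX.2], and excursion operators act on $\mathcal H_\emptyset$ and $\mathcal K_\emptyset$. On $\mathcal H_\emptyset=C_c^\infty(G_b(F),\Lambda)$ this is the action through the Bernstein center. The subspace $\mathcal U_\emptyset$ consists of the functions with regular semisimple support.

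For a reductive $F$-group $M$, write $\bar C(M)$ for the coinvariants of $C_c^\infty(M(F),\Lambda)$ under conjugation.

**Lemma 2.1.** *The space $\mathcal K_\emptyset$ has an exhaustive filtration, stable under excursion operators, with graded pieces $\bar C(H_\beta)$ for $\beta\in B(H)$. The direct sum of the pieces with $\beta$ basic is a subspace.*

*Proof.* Filter by the strata of $\mathrm{Bun}_H$. The stratum $\beta$ is the classifying stack of an extension of $H_\beta(F)$ by a unipotent group. The unipotent group contributes once through $\gamma$ and once through the quotient, with inverse shifts and twists. So the stratum contributes the homology of $H_\beta(F)$ with coefficients in $C_c^\infty(H_\beta(F))$, whose degree $0$ part is $\bar C(H_\beta)$.

By the Künneth formula and Bernstein–Zelevinsky duality [FS, V.5, V.7], the object $\mathrm{diag}_!\Lambda$ and the functor $R\Gamma_c\circ\mathrm{diag}^*$ are the unit and counit of a self-duality of $D(\mathrm{Bun}_H)$. The same holds for locally closed substacks. Thus $R\Gamma_c(\mathcal M^H_\emptyset)$ is the Hochschild homology of $D(\mathrm{Bun}_H)$. This is additive in the semiorthogonal decomposition by strata, so the connecting maps vanish. ∎

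A strongly regular elliptic $\gamma_H\in H(F)$ defines a closed substack $[*/Z_H(\gamma_H)(F)]$ of $\mathcal M^H_\emptyset$. Restriction to it gives a linear form $O_{\gamma_H}$ on $\mathcal K_\emptyset$. It is the orbital integral on $\bar C(H)$ and vanishes on the other basic pieces.

### 2.2. Torus fixed points

We let $T$ act on affine Grassmannians through Teichmüller lifts. Let $\mathbb K$ be the fraction field of $H^*_T(*)$, and let $i_\nu$ be the inclusion of the fixed point $\nu\in X_*$.

The weight space $V(\nu)$ is the compactly supported cohomology of $\mathcal S_V$ on the semi-infinite orbit through $\nu$. Restriction to the fixed point gives a map
$$\mathrm{res}_\nu\colon V(\nu)\to H_T^*(i_\nu^*\mathcal S_V).$$
By the localization theorem it becomes an isomorphism over $\mathbb K$. If $V$ is irreducible and $\nu$ is extremal, the orbit meets the support in an affine cell. So $\mathrm{res}_\nu$ sends the Mirković–Vilonen basis vector to the Euler class
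$$\prod_{\alpha\in R^+}\alpha^{\langle\alpha,\nu\rangle^+}.\tag{2.1}$$

Let $V=\bigotimes V_i$ and $\underline\nu=(\nu_i)$ with $\sum\nu_i=0$. A class $w\in H^*_T(i_0^*\mathcal S_V)$ can be generized along the section $\underline\nu$ to distinct legs. We denote the result by $w|_{\underline\nu}$. The map $\mathrm{res}$ is defined in families, and constant terms commute with fusion. Therefore
$$\mathrm{res}_0(v)|_{\underline\nu}=\Big(\bigotimes\mathrm{res}_{\nu_i}\Big)(v_{\underline\nu}),\tag{2.2}$$
where $v_{\underline\nu}$ is the component of $v\in V(0)$ in $\bigotimes V_i(\nu_i)$.

## 3. Steinberg sections

### 3.1. Matching regular classes

Choose a central extension $H_1\to H$ by a split torus $Z_1$, with $H_{1,\rm der}$ simply connected. Let $T_1$ be its maximal torus. Put $\mathfrak c=T/W$ and $\mathfrak c_1=T_1/W_H$, and let $\epsilon\colon\mathfrak c\to G$ and $\epsilon_1\colon\mathfrak c_1\to H_1$ be Steinberg sections [Ste]. A superscript $\circ$ denotes the locus $\delta\neq0$.

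Over $\mathfrak c_1^\circ$, the stacks $[H_1^\circ/H]$ and $[G/G]\times_{\mathfrak c}\mathfrak c_1^\circ$ are gerbes banded by the same torus $J$. Let $\Phi$ be the equivalence between them which takes $\epsilon_1$ to $\epsilon$. It is given by the affine variety
$$\mathcal P=(G\times H\times\mathfrak c_1^\circ)/J,$$
a $G$-torsor over $H_1^\circ$ and an $H$-torsor over $G\times_{\mathfrak c}\mathfrak c_1^\circ$. It preserves the induced torsors under $G/G_{\rm der}$.

For a Coxeter element $c$, the endomorphism $1-c$ of the torus of $H_{1,\rm der}$ is an isogeny. Hence, for some $n\ge1$, there is a homomorphism $t\colon Z_1\to T\cap H_{\rm der}$ with
$$t(z)\,z^n\epsilon_1(a)\,t(z)^{-1}=\epsilon_1(z^na).$$
From now on $Z_1$ acts on $H_1$ through $n$-th powers. The homomorphism $t$ lifts this action to $\mathcal P$, so $\Phi$ is $Z_1$-invariant.

As $\mathrm{Pic}(T_1^\circ)=0$, we can fix an isomorphism
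$$\Phi(\mathrm{triv},t)\simeq(\mathrm{triv},t)\quad\text{over }T_1^\circ,\tag{3.1}$$
compatible with the $G/G_{\rm der}$-torsors.

### 3.2. Behavior along the walls

Let $H_1^\flat\subset H_1$ be the open subset where no root in $R'$, and at most one pair of roots in $R_H$, takes the value $1$.

**Lemma 3.1.** *The functor $\Phi$ extends canonically to $[H_1^\flat/H]\to[G/G]$.*

*Proof.* At a semisimple point of $H_1^\flat$, the centralizers in $G$ and in $H$ are the same connected group. By Luna's slice theorem, $[H_1/H]$ and $[G/G]\times_{\mathfrak c}\mathfrak c_1$ are isomorphic étale locally on $\mathfrak c_1$ near its image. Two regular sections are locally isomorphic, so we may arrange that $\epsilon_1$ goes to $\epsilon$.

These local extensions of $\Phi$ agree canonically on the regular locus, which is a neutralized gerbe. Its complement has codimension at least $2$ in the smooth variety $H_1^\flat$, so they glue. ∎

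By a *lattice* we mean an extension of a torsor across a divisor. Let $y$ be a point of the curve with local equation $\varpi$, and let $\alpha\in R^+$. Suppose that $t\in T_1(B_y^+)$ is such that $\alpha(t)-1$ generates $(\varpi)$, and $\beta(t)-1$ is a unit for $\beta\ne\pm\alpha$. We describe lattices in $\Phi(\mathrm{triv},t)$ using (3.1).

**(W1)** If $\alpha\in R_H$, then Lemma 3.1 provides a $T$-stable lattice $m_\alpha(\varpi)$.

**(W2)** If $\alpha\in R'$, then each integral isomorphism $\epsilon_1(t)\simeq t$ transports the standard lattice of $\epsilon(t)$ to a lattice in $\Phi(\mathrm{triv},t)$. Now $\epsilon(t)$ is locally conjugate to $u_\alpha(1)t$, which is conjugate to $t$ by $u_\alpha((1-\alpha(t))^{-1})$. So these lattices are the $m_\alpha(\varpi)u_\alpha(x/\varpi)$ with $x\in\mathbb G_m$. Their closure is a canonical projective line of $t$-stable lattices. Its fixed points are $m_\alpha$ and $m_\alpha-\alpha^\vee$, with tangent weights $\alpha$ and $-\alpha$.

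In both cases $m_\alpha\in Q$ is the order of a $T$-valued function along the irreducible divisor $\alpha=1$. It therefore depends only on $\alpha$.

Next let $t\in\nu(\varpi)T_1(B_y^+)$, with $\alpha(t)-1$ a unit whenever $\langle\alpha,\nu\rangle=0$. The $T$-stable lattices are the $\lambda(\varpi)$ with $\lambda\in X_*$. Conjugation by $N_H(T)$ acts on the pairs $(\nu,\lambda)$ through $W_H$, by
$$w(\nu,\lambda)=(w\nu,\,w\lambda+o(w,\nu)),\qquad o(w,\nu)\in Q.\tag{3.2}$$
Indeed, $w$ changes (3.1) by a map $T_1^\circ\to T\cap G_{\rm der}$, and the order at $t$ of such a map depends only on $\nu$.

Above each orbit $W_H\nu$ we fix one orbit $\Sigma$ for (3.2), with second coordinates in $Q$. Put
$$\sigma_\nu=\sum_{(\nu,\lambda)\in\Sigma}e^\lambda\in\Lambda[Q].$$
The stabilizer of $\nu$ is generated by reflections $s_\alpha$ with $\alpha\in R_H$. Each acts on $\lambda$ by an affine involution, hence moves $\lambda$ by a multiple of $\alpha^\vee$. As $\kappa(\alpha^\vee)=1$, all terms of $\sigma_\nu$ have the same value at $\kappa$. Thus
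$$\sigma_\nu(\kappa)\neq0.\tag{3.3}$$

### 3.3. Transfer factors

Let $a\in\mathfrak c_1^\circ(F)$, and let $\gamma_H\in H(F)$ lie in the stable class defined by $a$. A matching $\gamma\in G_b(F)$ has an invariant $\mathrm{inv}(\gamma)\in B(J_a)$, the position of $(\mathcal E_b,\gamma)$ relative to $(\mathrm{triv},\epsilon(a))$.

**Lemma 3.2.** *Up to a constant, and up to replacing $\kappa$ by $\kappa^{-1}$,*
$$\Delta(\gamma_H,\gamma)=|(\delta/\delta_H)(a)|^{1/2}\,\kappa(\mathrm{inv}(\gamma))^{-1}.$$

*Proof.* The dependence on $\mathrm{inv}(\gamma)$ is known [LS], [Kal, §2]. So we may take $b=1$ and $\gamma=\epsilon(a)$. Let $d_F(a)$ be the quasi-split factor of [LS] at this pair, with the term $\Delta_{IV}$ omitted. It is locally constant, and equals $1$ when $J_a$ is split. We must show that $d_F=1$.

Choose a totally imaginary number field $k$ with $k_v=F$. For $a\in\mathfrak c_1^\circ(k)$ we have the product formula $\prod_ud_{k_u}(a)=1$ [LS, §6.4].

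For $u$ outside a finite set $S$, we have $d_{k_u}(a)=1$ whenever $a\in\mathfrak c_1(\mathcal O_u)$ and $\delta(a)\ne0$. Indeed, $\epsilon(a)$ then has regular reduction. By Hales' descent [Hal], the factor equals the Lie algebra factor, in the centralizer of the absolutely semisimple part, of an element with regular nilpotent reduction. This is $1$, because the factor is $1$ on the Kostant section [Kot].

Write $\mathfrak c_1=H_{1,\rm ab}\times\mathbb A^r$, and let $a\in\mathfrak c_1^\circ(F)$. Approximate its first coordinate by a point $a'\in H_{1,\rm ab}(k)$. Enlarge $S$ so that it contains $v$ and $a'$ is integral outside $S$. By strong approximation in $\mathbb A^r$, there is a $k$-point above $a'$ which is integral outside $S$, close to $a$ at $v$, and regular split at the other finite places of $S$. The product formula gives $d_F(a)=1$. ∎

## 4. Local models for the endoscopic correspondence

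### 4.1. Definitions

A *leg* is a dominant minuscule (possibly central) cocharacter $\mu$ of $H_1$, together with the elements $\sigma_\nu$ for $\nu\in W_H\mu$. We also allow legs $(0,r)$, where $\mu=0$ and $\sigma_0$ is replaced by any $r\in\Lambda[X_*]^{W_H}$.

Let $V_\mu$ and $V'_\mu$ be the irreducible representations of $\hat G$ and $\hat H_1$ with extremal weight $\mu$. Put
$$d_\mu=\sum_{\alpha\in R^+}|\langle\alpha,\mu\rangle|,\qquad d'_\mu=\sum_{\alpha\in R_H^+}|\langle\alpha,\mu\rangle|.$$
For a tuple $\underline\mu=(\mu_i)_{i\in I}$, write $\mathcal S$ and $\mathcal S'$ for the Satake sheaves of $V_{\underline\mu}=\boxtimes V_{\mu_i}$ and $V'_{\underline\mu}=\boxtimes V'_{\mu_i}$.

The *local model* $\mathcal N=\mathcal N_{\underline\mu}$ classifies the following data, modulo the action of $Z_1(B_D^+)$:

- points $\underline x\in\mathrm{Div}^I$ and an effective divisor $D_0$, with $D:=D_0+\sum x_i$;
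- an $H$-torsor $\mathcal E$ over $B_D^+$;
- a section $\gamma$ of $\mathcal E\times^HH_1$ with poles at the $x_i$ bounded by the $\mu_i$, such that $\delta(\gamma)\prod I_{x_i}^{d_{\mu_i}}=I_{D_0}$ as ideals of $B_D^+$.

We work with one value of $\deg D_0$ at a time. Let $E=\sum E_y\,y$ be the divisor of $(\delta/\delta_H)(\gamma)$ in $B_D^+$. Put $\mathcal L=\bigotimes_y\Lambda_y\langle-E_y\rangle$, where the Tate twist in $\Lambda_y$ is pulled back from $\mathrm{Div}^1$ along $y$.

Let $p\colon\mathcal Y\to\mathcal N$ classify $G$-lattices in $\Phi(\mathcal E,\gamma)$. Such a lattice gives a section of a $\mathcal P$-bundle over $B_D$. We fix a finite-dimensional stable generating subspace of $\mathcal O(\mathcal P)$, and require its elements to have poles at most $mD$. The integer $m$ is large, and may be increased at will.

**Lemma 4.1.** *i) The map $p$ is, v-locally on the target, a closed subspace of a bounded part of an affine Grassmannian. The same holds for bounded $H$-lattices in $\Phi^{-1}$ of a given $G$-object.*

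*ii) For $N\gg0$, the complex $Rp_*\mathcal S$ descends to the stack $\mathcal N_N$ of $N$-jets.*

*Proof.* Choose a faithful representation of $G$. The vector bundle which $\Phi$ attaches to it on the affine variety $H_1^\circ$ is an equivariant summand of a trivial bundle. Over $B_D$ it is therefore of the form $P=eL_0[1/I_D]$, for a lattice $L_0$ and an idempotent $e$. A bounded lattice $L\subset P$ satisfies $I_D^{m'}eL_0\subset L\subset I_D^{-m'}L_0$ for a fixed $m'$.

The $e$-stable lattices within a fixed large distance of $L_0$ form a proper space over the base. At each geometric point it contains $eL_0\oplus(1-e)L_0$, so it is a v-cover. Thus $P$ has a lattice v-locally, and its lattices form an affine Grassmannian. The $G$-lattices are those for which the tensors defining $G$ are integral. This condition and boundedness are closed. The argument is symmetric in $G$ and $H$, which proves i).

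If $\gamma$ and $\gamma'$ agree to high order, then $e'$ maps $P$ isomorphically to $P'$. This isomorphism respects the tensors and the automorphisms to high order, and satisfies the cocycle condition to high order. The errors act trivially on bounded lattices and on their images in a truncated Hecke stack. This proves ii). ∎

### 4.2. The dimension estimate

Let $\mathcal N^0\subset\mathcal N$ be the open substack defined by two conditions:

- the $x_i$ are pairwise distinct and not in $D_0$;
- each $y\in D_0$ has multiplicity at most $2$, and exactly one pair of roots takes the value $1$ at $\gamma(y)$.

**Proposition 4.2.** *Restriction is a bijection*
$$\mathrm{Hom}_{\mathcal N}(Rp_*\mathcal S,\mathcal S'\otimes\mathcal L)\ \xrightarrow{\ \sim\ }\ \mathrm{Hom}_{\mathcal N^0}(Rp_*\mathcal S,\mathcal S'\otimes\mathcal L).$$

We need a lemma. Let $Z$ be a constructible subset of a jet scheme of $\mathbb A^n_F$. Suppose that $Z(K)$ is stable under all $F$-algebra automorphisms of $K[[t]]$, for every algebraically closed $K$. At a geometric point $B_y^+$ is abstractly a power series ring, so $Z$ defines a set of geometric points of $(B_y^+/I_y^N)^n$.

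**Lemma 4.3.** *If the stalks of a sheaf $\mathcal F$ on $(B_y^+/I_y^N)^n$ vanish outside $Z$, then $H^j_c(\mathcal F)=0$ for $j>2\dim Z$.*

*Proof.* Forget the top coefficient of one coordinate. The geometric fibers of this projection are affine lines, and $Z$ meets each in a finite or cofinite set. Hence $R^0_!\mathcal F$ is supported on the image of $Z$. The sheaves $R^1_!\mathcal F$ and $R^2_!\mathcal F$ are supported on the locus of infinite fibers, which has dimension at most $\dim Z-1$. Higher direct images vanish. Now use induction. ∎

*Proof of Proposition 4.2.* Put $d'=\sum d'_{\mu_i}$. The sheaf $\mathcal S'$ is the direct image of $\Lambda\langle d'\rangle$ from the convolution version of $\mathcal N$. By adjunction we may pass to that version. By Lemma 4.1 ii) and [FS, VI.4.1] we may also pass to $N$-jets. It then suffices to show that the local Ext sheaves supported outside $\mathcal N^0$ vanish in degrees $\le1$.

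This can be checked on the smooth cover $\mathcal N'$ on which
$$\gamma=k_0\prod_i\mu_i(\varpi_i)k_i.$$
Its coordinates are $\underline x$, $D_0$, and the $N$-jets along $D$ of the elements $k_i\in H_1$ and of equations $\varpi_i$ for the $x_i$.

*Step 1): $\mathcal N'$ is smooth.* Locally the $k_i$ lie in translates of the big cell, an open subset of an affine space. Choose a point $\infty\notin D$. Lift the coordinates of the $k_i$ and the $\varpi_i$ to functions on the curve with a pole of large bounded order at $\infty$. The space $\mathbb A$ of such lifts is a torsor over $\mathcal N'$ under a positive Banach–Colmez space.

On the other hand, a point of $\mathbb A$ consists of $\underline x$, these global functions, and an open and closed part $D_0$ of the divisor of $\delta(\gamma)\prod\varpi_i^{d_{\mu_i}}$, subject to open conditions. So $\mathbb A$ is étale over a positive Banach–Colmez space over $\mathrm{Div}^I$. Hence $\mathcal N'$ is smooth. Its dimension $n$ is $|I|$ plus the dimension of the space of all jets along a fixed $D$.

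Let $i$ be the inclusion of the complement of $\mathcal N^0$. By duality it remains to prove that, for $U$ separated and étale over $\mathcal N'$,
$$H^j_c(U,i_*i^*Rp_*\mathcal S)=0\quad\text{for } j>2n+\deg E-d'-2.\tag{4.1}$$

*Step 2): estimates at one point.* Let $y\in D$. Put $v=\mathrm{val}_y\,\delta$ and $v'=\mathrm{val}_y\,\delta_H$. Let $c$ be the rank minus the split rank of the centralizer of $\gamma$ over $B_y$. Let $d'_y$ be the sum of the $d'_{\mu_i}$ with $x_i=y$. Define
$$\varepsilon_y=\begin{cases}0&\text{if at least two }x_i\text{ equal }y,\text{ or if }y\notin D_0,\\ 1&\text{if exactly one }x_i\text{ equals }y\text{ and }y\in D_0,\\ 1&\text{if no }x_i\text{ equals }y\text{ and }y\text{ satisfies the condition for }\mathcal N^0,\\ 2&\text{otherwise.}\end{cases}$$

By [Chi], the variety of lattices which $\gamma$ moves to relative position $\lambda$ is empty or has dimension $\langle\rho,\lambda\rangle+\frac12(v-c)$. By Lemma 4.3 and perversity, the contribution of $y$ to the stalk of $Rp_*\mathcal S$ lies in degrees $\le v-c$.

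We claim that the jets at $y$ with given $(c,v,v',\varepsilon_y)$ have codimension at least
$$\tfrac12(d'_y+v'-c)+\varepsilon_y.\tag{4.2}$$
This concerns constructible sets defined over $\mathbb Q$. So we may compute their measure over $\mathbb F_q((t))$, for $q$ large of large characteristic. Give the maximal compact subgroups of tori volume $1$.

By Chi's formula for $H_1$ and the semismallness of convolution, the orbital integral of the convolution of the functions $1_{K\mu_iK}$ is $O(q^{(d'_y+v'-c)/2})$. The bound is uniform, because $\gamma$ varies in a bounded family. By the Weyl integration formula, the measure in question is
$$O\big(q^{-d'_y}\cdot q^{-v'}\cdot q^{(d'_y+v'-c)/2}\cdot\mathrm{vol}\,\Omega\big),$$
where $\Omega$ is the relevant subset of the maximal tori with invariant $c$. We therefore need $\mathrm{vol}\,\Omega=O(q^{c-\varepsilon_y})$. This is clear if $c\geq\varepsilon_y$. There are three other cases.

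- Let $c=0$ and $\varepsilon_y=1$. If $y=x_i$, the Newton point is integral, hence lies in $W_H\mu_i$ because $\mu_i$ is minuscule. Otherwise it is $0$. As $y\in D_0$, some root orthogonal to it is congruent to $1$. This is one condition.
- Let $c=0$ and $\varepsilon_y=2$. Then two independent roots are congruent to $1$, or one root is congruent to $1$ modulo $t^2$. These are two conditions.
- Let $c=1$ and $\varepsilon_y=2$. The torus is twisted by a reflection $s_\alpha$. A general integral element has $\mathrm{val}(\alpha-1)=\frac12$ and no other root congruent to $1$, so it has $\varepsilon_y=1$. Thus $\Omega$ is subject to one condition.

This proves (4.2).

*Step 3): conclusion.* Stratify $\mathcal N'$ by the multiplicities in $D$ and by the invariants above. Consider a stratum on which $D$ has $s$ distinct points. Its codimension is $|I|-s$ plus the sum of the local codimensions. By Step 2) and Lemma 4.3, it contributes to (4.1) only in degrees at most
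$$2n+\deg E-d'-2\Big(|I|-s+\sum_y\varepsilon_y\Big).$$
The bracket is at least $1$ outside $\mathcal N^0$. ∎

### 4.3. The local correspondence

Over $\mathcal N^0$ we define a relative cycle in $\mathcal Y$, one part of $D$ at a time.

- Along the part of $D_0$ where the vanishing root lies in $R_H$, take the lattice of Lemma 3.1.
- At a point of $D_0$ where it lies in $R'$, the element $\gamma(y)$ is regular semisimple in $H_1$. Take the projective line (W2).
- At $x_i$, the condition $x_i\notin D_0$ forces the Newton point to lie in $W_H\mu_i$. By the Hodge–Newton decomposition, $\gamma$ is locally conjugate to an element $t$ as in (3.2). Take the lattices $\lambda(\varpi_i)$, weighted by the coefficients of $\sigma_\nu$.

This cycle is a weighted union of bundles of products of projective lines. On it $\mathcal S=\Lambda\langle\sum d_{\mu_i}\rangle$. Each line has $E_y=2$, and $E_{x_i}=d'_{\mu_i}-d_{\mu_i}$. So integration over the cycle is a map $Rp_*\mathcal S\to\mathcal S'\otimes\mathcal L$. By Proposition 4.2 it extends uniquely to a map
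$$\mathsf t_{\underline\mu}\colon Rp_*\mathcal S\longrightarrow\mathcal S'\otimes\mathcal L\quad\text{on }\mathcal N.$$
The uniqueness is local. Hence $\mathsf t$ *factorizes*: where $D$ is a disjoint union, $\mathsf t$ is the tensor product of the maps for the two parts.

## 5. Fusion

Let $\underline\lambda=(\lambda_i)$ be a tuple of legs. Let $v\in\bigotimes V_{\lambda_i}$ be $\hat G$-invariant, and let $\xi$ be an $\hat H_1$-invariant linear form on $\bigotimes V'_{\lambda_i}$. Define
$$p_\nu=\sigma_\nu\prod_{\alpha\in R^+}e^{\langle\alpha,\nu\rangle^+m_\alpha}\prod_{\alpha\in R'\cap R^+}(1-e^{-\alpha^\vee})^{\langle\alpha,\nu\rangle^+},$$
$$\chi(\xi,v)=\sum_{\underline\nu}\xi_{\underline\nu}\,v_{\underline\nu}\prod_ip_{\nu_i}.\tag{5.1}$$
Here $\nu_i\in W_H\lambda_i$ and $\sum\nu_i=0$, and $\xi_{\underline\nu},v_{\underline\nu}$ are coordinates in the Mirković–Vilonen bases.

**Proposition 5.1.** *The element $\chi=\chi(\xi,v)$ is $W_H$-invariant. Over the locus where the legs $\underline\lambda$ coincide,*
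$$\xi\circ\mathsf t_{\underline\mu,\underline\lambda}\circ v=\mathsf t_{\underline\mu,(0,\chi)}.$$

*Proof.* The left side is a map on $\mathcal N_{\underline\mu,0}$. By Proposition 4.2 it is determined on $\mathcal N^0_{\underline\mu,0}$, where the last point $y$ is disjoint from the rest of $D$. By factorization we may assume that $\underline\mu$ is empty and $D=y$. The $\gamma$-stable $G$-lattices then form a local system with fiber $X_*$, which is constant on the connected cover $T_1^\circ(B_y^+)$. So the map is $\mathsf t_{(0,\chi)}$ for some $\chi\in\Lambda[X_*]^{W_H}$.

We compute $\chi$ by working $T$-equivariantly at a general point $t_0\in T_1(F)$. For $\lambda\in X_*$, let $v^\lambda$ be the class on the fiber of $\mathcal Y$ obtained by creating $v$ at the lattice $\lambda(\varpi)$. Put $w^\lambda=\mathsf t_{\underline\lambda}(v^\lambda)\in H^0_T(i_0^*\mathcal S')$. Then $\chi=\sum_\lambda\xi(w^\lambda)e^\lambda$.

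Put $n_\alpha=\sum_i\langle\alpha,\nu_i\rangle^+$. By (2.1) and (2.2) for $H_1$,
$$\xi(w^\lambda)=\sum_{\underline\nu}\xi_{\underline\nu}\cdot w^\lambda|_{\underline\nu}\prod_{\alpha\in R_H^+}\alpha^{-n_\alpha}.\tag{5.2}$$

To find $w^\lambda|_{\underline\nu}$, separate the legs. Take $\varpi_i=\varpi-i[u]$, with $u$ in a small disc, and $\gamma=t_0\prod\nu_i(\varpi_i)$. For $u\neq0$, the function $\alpha(\gamma)$ is a rational function of degree $n_\alpha$ in $\varpi/[u]$. As $t_0$ is general, it takes the value $1$ at $n_\alpha$ simple points, and these points are distinct for distinct $\alpha\in R^+$. So the family lies in $\mathcal N^0$ for $u\ne0$.

A $T$-fixed point of the cycle of §4.3 is a collection of cocharacters, one at each point of $D$. At $u=0$ it specializes to the lattice given by their sum, which we call its degree. The generization of $v^\lambda$ restricts to zero at fixed points of degree different from $\lambda$. By (2.1) and (2.2), it restricts to $v_{\underline\nu}\prod_{\alpha\in R^+}\alpha^{n_\alpha}$ at those of degree $\lambda$.

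Now integrate by the localization formula, using (W1) and (W2):
$$\sum_\lambda w^\lambda|_{\underline\nu}\,e^\lambda=v_{\underline\nu}\prod_i\sigma_{\nu_i}\prod_{\alpha\in R^+}(\alpha\,e^{m_\alpha})^{n_\alpha}\prod_{\alpha\in R'\cap R^+}\Big(\frac{1-e^{-\alpha^\vee}}{\alpha}\Big)^{n_\alpha}.$$
Substituting in (5.2) gives (5.1). ∎

Fix $\hat H$-equivariant surjections $\mathrm{pr}_\mu\colon V_\mu\to V'_\mu$. They are unique up to scalars.

**Proposition 5.2.** *After rescaling the $\mathrm{pr}_\mu$, we have, for legs with the elements $\sigma_\nu$ of §3.2,*
$$\chi(\xi,v)(\kappa)=\xi\big((\textstyle\bigotimes\mathrm{pr}_{\lambda_i})\,v\big).$$

*Proof.* We have $p_\nu(\kappa)\ne0$, by (3.3) and because $\kappa(\alpha^\vee)\neq1$ for $\alpha\in R'$. Hence there are $c_\nu\in\Lambda^\times$ such that the $\underline\nu$-term of (5.1) at $\kappa$ equals
$$\xi(\mathrm{pr}\,v_{\underline\nu})\prod_ic_{\nu_i}.\tag{5.3}$$
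The elements $p_\nu$ and $c_\nu$ make sense for all $\nu\in X_*(T_1)$, minuscule or not. So does the term (5.3), for invariants $v,\xi$ of $\bigotimes V_{\nu_i}$ and $\bigotimes V'_{\nu_i}$.

As in the previous proof, this term is a product of three elements of $\mathbb K$:

- the restriction $v|_{\underline\nu}$;
- the $\underline\nu$-component of the linear form $\xi$ on $H_T^*(i_0^*\mathcal S')\otimes\mathbb K$;
- the sum, over the fixed points of the cycle attached to $t_0\prod\nu_i(\varpi_i)$, of $\kappa(\text{degree})$ divided by the Euler class.

Each is $W_H$-equivariant in $\underline\nu$ by transport of structure, since $\kappa$ is $W_H$-invariant. So (5.3) is $W_H$-invariant. The factor $\xi(\mathrm{pr}\,v_{\underline\nu})$ is invariant as well. For $w\in W_H$ put $d_w(\nu)=c_{w\nu}/c_\nu$. It follows that $\prod_id_w(\nu_i)=1$ whenever there are invariants $v,\xi$ with non-zero $\underline\nu$-components.

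This applies to $(\nu,-\nu)$. It also applies to $(\nu,\nu',-\nu-\nu')$ when $\nu,\nu'$ lie in one closed chamber for $R$. Thus $d_w$ is a character on each chamber.

Let $\beta$ define a wall of a chamber, and take $\omega$ in that chamber with $\langle\beta,\omega\rangle=1$. The relation also applies to $(\omega,s_\beta\omega,-\omega-s_\beta\omega)$. For $\hat G$, use the highest weight vector in $\wedge^2V_\omega$ of weight $\omega+s_\beta\omega$. For $\hat H_1$, use the same vector if $\beta\in R_H$, and the Cartan component otherwise. So the characters on adjacent chambers agree, and $d_w$ is a character of $X_*(T_1)$. For any given finite set of weights, only finitely many of these relations are needed.

For $\alpha\in R_H$, the character $d_{s_\alpha}$ is trivial on $\alpha^\perp$. So $d_{s_\alpha}(\nu)=e_\alpha^{\langle\alpha,\nu\rangle}$ for some $e_\alpha\in\Lambda^\times$. Choose $d\in\hat T$ with $d(\alpha^\vee)=e_\alpha^{-1}$ for the simple roots $\alpha$ of $H$. Then $c_\nu/d(\nu)$ is $W_H$-invariant, and can be absorbed in $\mathrm{pr}$. Finally $\prod_id(\nu_i)=1$. ∎

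## 6. The global correspondence

Fix a torsion-free open subgroup $\Xi\subset Z_1(F)$ of finite index. Let $\mathcal M^1_{\underline\mu}$ be the quotient by $\Xi$ of the stack of triples $(\underline x,\mathcal E,\gamma)$. Here $\mathcal E$ is an $H$-bundle, and $\gamma$ is a meromorphic section of $\mathcal E\times^HH_1$, bounded by $\underline\mu$, with $\delta(\gamma)$ fiberwise non-zero.

This stack is finite étale over the support of $\mathcal S'$ in $\mathcal M^{H,\heartsuit}_I$. It maps to $\mathcal N$, with $D_0=\mathrm{div}\,\delta(\gamma)+\sum d_{\mu_i}x_i$. Let $\mathcal Y^{\rm gl}$ be the pullback of $\mathcal Y$. Beauville–Laszlo gluing gives a diagram
$$\mathcal M_I^{G,\heartsuit}\xleftarrow{\ p_G\ }\mathcal Y^{\rm gl}\xrightarrow{\ p_H\ }\mathcal M^1_{\underline\mu}.$$

*Both maps are proper.* For $p_H$ this is Lemma 4.1. A point of $\mathcal Y^{\rm gl}$ above $(\mathcal E,\gamma)$ consists of a lift of the characteristic polynomial of $\gamma$ to $\mathfrak c_1$, modulo $\Xi$, and a bounded $H$-lattice. The lattices are again covered by Lemma 4.1.

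The image of the lift in $H_{1,\rm ab}$ has a prescribed divisor and a prescribed image in $G_{\rm ab}$. As $H$ is elliptic, it varies modulo $\Xi$ in a finite étale cover. The map $\mathfrak c_1\to\mathfrak c\times H_{1,\rm ab}$ is finite. So the remaining coordinates satisfy monic equations, and range over a closed bounded subset of a Banach–Colmez space. Such a subset is proper.

Moreover $\mathcal Y^{\rm gl}$ is an Artin v-stack. Indeed, before dividing by $\Xi$, it is locally closed in a Banach–Colmez space over $\mathrm{Bun}_G\times\mathrm{Bun}_H$ and the space of divisors. For both maps the natural transformation $Rp_!\to Rp_*$ is an isomorphism, since this holds v-locally on the target.

*The sheaf $\mathcal L$ is canonically trivial on $\mathcal M^1_{\underline\mu}$.* For an effective divisor $E$ and $n>0$, the quotient of $\mathcal{BC}(\mathcal O(n)(E))$ by $\mathcal{BC}(\mathcal O(n))$ is the space of sections on $E$. So $\bigotimes_y\Lambda_y(-E_y)$ is the ratio of the top compactly supported cohomologies of these two spaces. Direct image along $a\in F^\times$ acts on each of them by $|a|$, as it does on the coinvariants of $C_c^\infty(F)$.

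Hence each isomorphism $\mathcal O(E)\simeq\mathcal O(\deg E)$ trivializes $\mathcal L$ up to a constant line, and multiplying it by $a$ multiplies the trivialization by $|a|^{1/2}$. This is additive in $E$. On $\mathcal M^1_{\underline\mu}$ we have $E=\mathrm{div}(\delta/\delta_H)$, and we use the isomorphism $\delta/\delta_H\colon\mathcal O(E)\to\mathcal O$.

Fix Haar measures. Compose the map $R\pi_!(\mathcal S|_{\mathrm{Sht}^\heartsuit})\to R\pi_!(\mathcal S|_{\mathcal M^{G,\heartsuit}})$ with $p_G^*$, then with $\mathsf t_{\underline\mu}$, and then with the normalized trace to $\mathcal M^H_I$. This gives
$$\mathsf T_{\underline\mu}\colon\mathcal U_{V_{\underline\mu}}\longrightarrow\mathcal K_{V'_{\underline\mu}}.$$
Write $\mathsf T^r_{\underline\mu}$ for the map with an additional leg $(0,r)$. It does not depend on the position of that leg, because $\mathrm{Div}^1$ is connected.

Call $r\in\Lambda[X_*]^{W_H}$ *adapted* if its image in $\Lambda[X_*/|W|Q]$ is a multiple of $\sum\kappa(\lambda)^{-1}e^\lambda$. The sum runs over the $\lambda$ whose class in $\pi_1(G)$ is that of $b$. There are adapted $r$ with $r(\kappa)\ne0$. Adaptedness is preserved under multiplication by $\Lambda[Q]^{W_H}$.

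**Theorem 6.1.** *i) We have $\xi\circ\mathsf T^r_{\underline\mu,\underline\lambda}\circ v=\mathsf T_{\underline\mu}^{r\chi(\xi,v)}$.*

*ii) Let $r$ be adapted, let $f\in\mathcal U_\emptyset$, and let $\gamma_H\in H(F)$ be elliptic and $G$-regular with centralizer $J$. Then*
$$O_{\gamma_H}(\mathsf T^r_\emptyset f)=\frac{r(\kappa)}{|H^1(F,J)|}\sum_\gamma\Delta(\gamma_H,\gamma)\,O_\gamma(f).\tag{6.1}$$

*Proof.* Part i) is Proposition 5.1, applied to the tuple $(\underline\lambda,(0,r))$.

For ii), lift $\gamma_H$ to $H_1(F)$, with image $a\in\mathfrak c_1(F)$. The Steinberg sections identify the fibers of both stacks over $a$ with $\mathrm{Bun}_J$, and $\Phi$ with the identity. The leg $(0,r)$ translates the components by the image of $r$ in $\Lambda[B(J)]$.

As $J$ is elliptic, the image of $Q$ in $B(J)$ is $H^1(F,J)$, which is killed by $|W|$. So the image of $r$ is
$$\frac{r(\kappa)}{|H^1(F,J)|}\sum\kappa(\lambda)^{-1}[\lambda],$$
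summed over the $\lambda\in B(J)$ above the class of $b$. The component of $\gamma_H$ has trivial image in $\pi_1(H)$, so $\kappa$ takes the value $1$ on it. The trivialization of $\mathcal L$ contributes $|(\delta/\delta_H)(a)|^{1/2}$. Now apply Lemma 3.2. ∎

## 7. Moving off the singular locus

In this section and in §§8.1–8.2 we assume:

**(M)** $\hat H$ contains no simple factor of $\hat G$ of type $E_8$, $F_4$ or $G_2$.

### 7.1. Minuscule legs suffice

Put $\mathbb G=\hat G\times\hat H_1$. For a finite set $\Pi$ of minuscule cocharacters, put $\mathbf F=\bigoplus_{\mu\in\Pi}\mathrm{Hom}(V_\mu,V'_\mu)$.

**Lemma 7.1.** *In characteristic $0$, one can choose $\Pi$ such that $\mathrm{pr}=(\mathrm{pr}_\mu)\in\mathbf F$ has a closed $\mathbb G$-orbit, with stabilizer the diagonal $\hat H$. Moreover, for every $V\in\mathrm{Rep}(\hat G)$, the maps*
$$V\to\textstyle\bigotimes V_{\mu_i}\xrightarrow{\ \mathrm{pr}\ }\bigotimes V'_{\mu_i},$$
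*with $\hat G$-equivariant first arrow, are jointly injective.*

*Proof.* First, no simple factor of $\hat H$ is adjoint. Its diagram is a proper connected subdiagram of an extended Dynkin diagram of $\hat G$. The order of its fundamental group is the greatest common divisor of the dual Kac labels outside that subdiagram. If this is $1$, an adjoint factor has type $E_8$, $F_4$ or $G_2$, contrary to (M). It exceeds $1$ only for $A_7\subset E_7$ and $A_7,D_8,A_8\subset E_8$. There it equals $2,2,2,3$, which is less than the connection index.

So each simple factor acts non-trivially on some minuscule representation. It follows that the weights of minuscule representations generate $X_*(T_1)$. Choose $\Pi$ stable under duality, with generating weights.

Let $(g,h)$ fix $\mathrm{pr}$. Modulo $\hat H$ we may take $h$ central. Then $g$ preserves the extremal lines of weights $\pm\nu$ in the duals of the $V_\mu$, for all $\nu\in W_H\Pi$. So $g\in\hat T$, and then $g=h$. Thus the stabilizer is $\hat H$.

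The weights come in opposite pairs, so the orbit of $\mathrm{pr}$ under $\hat T\times\hat T_1$ is closed. This group is the centralizer of the diagonal $\hat T$. By Luna's criterion [Lun2], the $\mathbb G$-orbit is closed. In particular, the orbit map $\hat G\to\mathbf F$ is a closed immersion. The surjectivity of $\mathcal O(\mathbf F)\to\mathcal O(\hat G)$ gives the last assertion. ∎

### 7.2. A cycle on a space of rational loops

Let $\theta_1,\dots,\theta_m$ be a list in which the short dominant coroot of each simple factor of $G$ occurs $2N$ times. Put $U=\boxtimes V_{\theta_i}$.

Let $\mathcal W$ be the variety of maps $w\colon\mathbb P^1\setminus\{1,\dots,m\}\to G$ with $w(\infty)=1$ and with pole at $i$ bounded by $\theta_i$. It is open in $\prod\mathrm{Gr}^{\le\theta_i}$. For $g\in G$, let $\mathcal Z_g\subset\mathcal W$ be the closed locus where $\delta(w(s)g)$ vanishes identically in $s$. Let $O\subset G\times\mathcal W^n$ be the open set of $(g,w_1,\dots,w_n)$ with $w_j\notin\mathcal Z_g$ for some $j$.

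**Proposition 7.2.** *For suitable $N$ and $n$, there is $v\in H^0_c(\mathcal W,\mathcal S_U)$ with non-zero image in $H^0(\prod\mathrm{Gr}^{\le\theta_i},\mathcal S_U)$, such that $v^{\otimes n}$ lifts to a class*
$$\tilde v\in H^0\big(G,\,R\,\mathrm{pr}_{G,!}(\mathcal S_U^{\boxtimes n}|_O)\big).$$

*Proof.* We work over $\mathbb C$ with rational coefficients. The result for large $\ell$ follows by constructibility.

A vector $v\in U^{\hat G}$ defines a class supported at the base point of the space in which all poles are at $0$. Scale the points $1,\dots,m$ to $0$ and generize. We obtain a $G$-equivariant Hodge class of weight $0$ in $H^0_c(\mathcal W,\mathcal S_U)$, whose image in the global cohomology is $v$.

Call a tuple of weights $\underline\nu$ *degenerate* if some root is orthogonal to all $\nu_i$. The degenerate tuples account for an exponentially small fraction of $\dim U$ as $N\to\infty$. On the other hand, $V_\theta$ is self-dual, and $V_\theta^{\otimes N}$ has polynomially many isotypic components, each of polynomial dimension per copy. By Cauchy–Schwarz, $\dim U^{\hat G}$ is at least $\dim U$ divided by a polynomial in $N$. So we can choose $v\ne0$ with $v_{\underline\nu}=0$ for all degenerate $\underline\nu$.

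We claim that $v$ restricts to zero on every $\mathcal Z_g$. Suppose first that $g\in T$. The $T$-fixed points of $\mathcal W$ are the loops $\prod\nu_i(s-i)$, and such a loop lies in $\mathcal Z_g$ only if $\underline\nu$ is degenerate. By (2.2) and the localization theorem, the equivariant restriction of $v$ to $\mathcal Z_g$ is torsion.

If its ordinary restriction were non-zero, it would pair non-trivially with some $\beta\in W_0H^0(\mathcal Z_g,i^!\mathcal S_U)$. The complex $i^!\mathcal S_U$ has weights $\geq0$. In the spectral sequence for equivariant cohomology, the differentials of $\beta$ therefore land in subquotients of
$$H^{1-k}(\mathcal Z_g,i^!\mathcal S_U)\otimes H^k(BT),$$
which have weights $\geq1$. So they vanish, and $\beta$ lifts to an equivariant class. Its pairing with a torsion class is zero, a contradiction.

The restrictions of $v$ to the $\mathcal Z_g$ are the stalks of a class $o\in H^0(G,\mathcal Q)$, where $\mathcal Q$ is the direct image with compact supports from the family $(\mathcal Z_g)$. The set where the stalk vanishes is open, invariant under conjugation, and contains $T$. Hence it is all of $G$.

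So $o$ vanishes on each member of some finite open cover of the manifold $G(\mathbb C)$. If the cover has $n$ members, then $o^{\otimes n}=0$. This is the restriction of $v^{\otimes n}$ to the complement of $O$. ∎

### 7.3. Deformation to the normal cone

Fix a point $y$ of the curve, with primitive equation $\varpi$, and trivialize $\mathcal E_b$ near $y$. For $a,u$ in a small disc $\mathbb D$, let $y_a$ be the point $\varpi_a=\varpi-[a]$. Consider the *cluster* of $m$ points $\varpi_a-i[u]$. Let $\mathrm{Gr}_U\to\mathbb D^2$ be the support of $\mathcal S_U$ in the Beilinson–Drinfeld Grassmannian at the cluster.

Over a test object $\mathrm{Spa}(R,R^+)$, adjoin to the functions near $y$ a variable $s$ with $[u]s=\varpi_a$. Modulo $s-i$, the resulting ring is the untilt at the $i$-th point, for every $u$. So we can form affine Grassmannians for its completions along $s=i$, as in [SW, Lecture 19]. Let $\widehat{\mathrm{Gr}}\to\mathbb D^2$ be the product of their Schubert varieties for the $\theta_i$. It is proper. For $u\ne0$ it equals $\mathrm{Gr}_U$, and for $u=0$ it is the analytification of $\prod\mathrm{Gr}^{\le\theta_i}$.

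Each factor is smooth away from its base point. It is resolved by a $\mathbb P^1$-bundle over a partial flag variety, in which one section is contracted. Hence the usual formula $\tau_{<0}Rj_*\Lambda\langle\dim\rangle$ defines a universally locally acyclic sheaf $\hat{\mathcal S}$, which restricts to $\mathcal S_U$ on every fiber.

Let $\hat{\mathcal W}\subset\widehat{\mathrm{Gr}}$ be the open subspace which is everything for $u\ne0$, and is $\mathcal W^{\rm an}$ for $u=0$. Lift the coordinates on the resolution to Witt vectors. This shows that, v-locally near $u=0$, each point of $\hat{\mathcal W}$ is given by a point $w$ of $\mathcal W$ with values in the functions on a small disc around $y$. Since
$$\frac1{s-i}=\frac{[u]}{\varpi_a-i[u]},$$
the loop $w(s)$ is a meromorphic function on that disc, equal to $1$ when $u=0$. Its lattice defines a map $\hat{\mathcal W}\to\mathrm{Gr}_U$. This map is the identity for $u\ne0$, and contracts $\mathcal W^{\rm an}$ to the base point. It does not depend on the choices, as one checks on geometric points.

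Generize $v$ to small $u\ne0$. The resulting class is eventually supported in any given quasi-compact open neighborhood $\mathcal V$ of the base point of $\mathrm{Gr}_U$. As $\mathcal S_U$ is universally locally acyclic, $R\pi_!(\mathcal S_U|_{\mathcal V})$ is locally constant near $u=0$ [FS, IV.2]. So the class extends over $u=0$, compatibly in $\mathcal V$. The limit over $\mathcal V$ of the fibers at $u=0$ is $H^0(i_0^!\mathcal S_U)=U^{\hat G}$. We conclude:

**(C)** For $u\neq0$, the generization of $v$ is the class obtained by creating a vector $v'\in U^{\hat G}$ and separating the legs.

The vector $v'$ is non-zero, because the cohomology of $(\widehat{\mathrm{Gr}},\hat{\mathcal S})$ is locally constant and $v$ has non-zero image in it.

By Lemma 7.1 there are $\hat G$-maps $\phi_i$ from the $V_{\theta_i}$ to tensor products of $V_\mu$'s such that $\mathrm{pr}\,\phi(v')\neq0$, where $\phi=\bigotimes\phi_i$. This vector is $\hat H$-invariant. After adding a central leg from $X_*(Z_1)$, it is $\hat H_1$-invariant. Choose an invariant form $\xi_0$ which does not kill it, and put
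$$\chi_0=\chi(\xi_0,\phi(v'))^n\in\Lambda[Q]^{W_H}.$$
By Proposition 5.2, $\chi_0(\kappa)\ne0$.

### 7.4. The extension theorem

**Theorem 7.3.** *There are maps of lisse sheaves $\tilde{\mathsf T}^r_{\underline\mu}\colon\mathcal H_{V_{\underline\mu}}\to\mathcal K_{V'_{\underline\mu}}$, linear in $r$, with the following properties.*

*i) Their composition with $\mathcal U\to\mathcal H$ is $\mathsf T^{r\chi_0}_{\underline\mu}$.*

*ii) For all invariants $v_1$ and $\xi$, we have $\xi\circ\tilde{\mathsf T}^r_{\underline\lambda}\circ v_1=\tilde{\mathsf T}_\emptyset^{r\chi(\xi,v_1)}$.*

*iii) The map $\tilde{\mathsf T}^r_\emptyset$ factors through $\bar C(G_b)$.*

*iv) For adapted $r$, formula (6.1) holds for $\tilde{\mathsf T}^r_\emptyset$ and every $f\in\mathcal H_\emptyset$, with $r(\kappa)$ replaced by $(r\chi_0)(\kappa)$.*

*Proof.* Write $V=V_{\underline\mu}$ and $V'=V'_{\underline\mu}$. By (E) we may assume that $\underline x$ stays away from $y$.

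*Construction.* For $\underline a\in\mathbb D^n$, consider the open subspace of $\mathrm{Sht}_I\times\prod_j\mathcal W^{\rm an}_{y_{a_j}}$ where
$$\delta(\gamma)\ne0,\quad\text{or}\quad w_j\notin\mathcal Z_{\gamma(y_{a_j})}\text{ for some }j.\tag{7.1}$$
Let $\hat{\mathcal U}_V$ be $R^0\pi_!$ of $\mathcal S_V\boxtimes\mathcal S_U^{\boxtimes n}$ on it. This is a sheaf in $(\underline x,\underline a)$. Cup product with the pullback of $\tilde v$ along $\gamma\mapsto\gamma(y)$ gives a map
$$\mathcal H_V\longrightarrow\hat{\mathcal U}_V|_{\underline a=0}.\tag{7.2}$$

For distinct $a_j$, take shtukas with legs at $\underline x$ and at the $n$ clusters $(a_j,u)$. The lattices at the clusters give a map to $\mathrm{Gr}_U^n$. Let $\widehat{\mathrm{Sht}}$ be the pullback along $\hat{\mathcal W}^n\to\mathrm{Gr}_U^n$. For $u\ne0$ it is the same space of shtukas. For $u=0$ it is $\mathrm{Sht}_I\times\prod\mathcal W^{\rm an}$.

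The union of the $\heartsuit$-locus for $u\ne0$ and of (7.1) for $u=0$ is open. To see this, write $\gamma=w_j(s)\gamma'$ near the $j$-th cluster, with $\gamma'$ regular there and equal to $\gamma$ at $u=0$. Then evaluate $\delta(\gamma)$ at $s=c$, for a general constant $c\in F$. At $u=0$ the value is $\delta(w_j(c)\gamma(y_{a_j}))$, and non-vanishing is an open condition.

Thus $\hat{\mathcal U}_V$ is the restriction to $u=0$ of a sheaf which equals $\mathcal U_{V\boxtimes U^{\boxtimes n}}$ for $u\neq0$. There we apply $\phi$ and $\mathsf T^r$. We extend over $u=0$ by (E), and annihilate each cluster with $\xi_0$. This gives a map $\hat{\mathcal U}_V\to\mathcal K_{V'}$ for distinct $a_j$. By (E) it extends to all $\underline a$. We define $\tilde{\mathsf T}^r_{\underline\mu}$ as its composition with (7.2).

*Part i).* Let $h$ be a section of $\mathcal U_V$. Its image under (7.2) is $h\boxtimes v^{\otimes n}$. Extend $h$ over a neighborhood of the base point of $\mathrm{Gr}_U^n$. The generization of $h\boxtimes v^{\otimes n}$ is the cup product of this extension with the generization of $v^{\otimes n}$. By (C), it is the class obtained from $h$ by creating $n$ copies of $v'$. Now apply Theorem 6.1 i).

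*Parts ii) and iii).* The map (7.2) is functorial in $V$ and compatible with fusion, so ii) follows from Theorem 6.1 i). The class $\tilde v$ is invariant under conjugation because $G$ is connected, and $\mathsf T$ factors through $\mathcal M^G$. This gives iii).

*Part iv).* Let $a_0\in\mathfrak c(F)$ be the image of $\gamma_H$. Multiply $f$ by the characteristic function of a small neighborhood of $a_0$. For this piece, iv) follows from i). So we may assume that the support of $f$ lies over the complement of a closed ball $\Omega$ around $a_0$, and we must show that $O_{\gamma_H}(\tilde{\mathsf T}^r_\emptyset f)=0$.

Fix small distinct $a_j$, and a point $y_0$ away from the clusters. Before annihilation, our construction gives a section $k$ of $\mathcal K$ over a disc in $u$. The correspondence preserves characteristic polynomials. So for small $u\ne0$, the section $k$ comes from the open substack where the image of $\gamma(y_0)$ in $\mathfrak c$ lies outside $\Omega$.

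Let $\mathcal B$ be a small quasi-compact open neighborhood of $\gamma_H$ in the space of meromorphic automorphisms of the trivial $H$-bundle with legs at the clusters. Let $\bar{\mathcal B}$ be its closure. We may assume that $\gamma(y_0)$ lies over $\Omega$ on $\bar{\mathcal B}$. We may also assume that no point of $\bar{\mathcal B}$ preserves a proper parabolic reduction. Indeed, the characteristic polynomial of such a point lifts to $T/W_M$ for a proper Levi $M$. This is a closed condition, by the properness argument of §6, and it fails at $\gamma_H$.

Let $A$ be a cocompact lattice in the center of $H(F)$. We claim that $\bar{\mathcal B}\times[*/A]\to\mathcal M^H$ is proper. For this, take an irreducible representation of $H_{\rm ad}$ with regular highest weight. In it, the non-zero homomorphisms between two bundles, taken modulo $F^\times$, form a proper space [FS, II.3]. Consider the closed subspace of those which intertwine the two automorphisms and lie in the cone over the wonderful compactification.

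If such a homomorphism lay generically in the boundary, it would define a parabolic reduction preserved by $\gamma$. So it is generically invertible. Since both bundles have degree $0$, it is an isomorphism. Thus the isomorphisms form a proper space modulo the center, which proves the claim.

Pullback, followed by the augmentation of the homology of $A$, now gives a map $\mathcal K\to R^0\pi_*(\mathcal S'|_{\mathcal B})$. It kills $k$ for $u\neq0$. The space $\mathcal B$ is a pro-$p$ cover of a quasi-compact space étale over the Grassmannian. So the target is an increasing union of sheaves, each locally constant near $u=0$. Hence the image of $k$ vanishes at $u=0$ as well. Restricting to $\gamma_H$ and annihilating the clusters, we obtain
$$\mathrm{vol}(J(F)/A)\cdot O_{\gamma_H}(\tilde{\mathsf T}^r_\emptyset f)=0.$$
The volume is a unit in $\Lambda$. ∎

## 8. Proof of the Main Theorem

### 8.1. Excursion operators

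Let $\zeta\in\bar{\mathbb Q}[\hat G^n]^{\hat G}$ and $\tau_1,\dots,\tau_n\in W_F$. Let $z$ be the function $\varphi\mapsto\zeta(\varphi(\tau_1),\dots,\varphi(\tau_n))$. It acts on $\mathcal H_\emptyset$, and through $\eta^*$ on $\mathcal K_\emptyset$. Write $\mathrm{ad}(z)$ for the commutator action on $\mathrm{Hom}(\mathcal H_\emptyset,\mathcal K_\emptyset)$.

**Proposition 8.1.** *There are an integer $k$, independent of $\ell$, and $\chi_1\in\Lambda[Q]^{W_H}$ with $\chi_1(\kappa)\neq0$, such that $\mathrm{ad}(z)^k\,\tilde{\mathsf T}_\emptyset^{r\chi_1}=0$ for all $r$.*

*Proof.* We begin in characteristic $0$. Extend $\zeta|_{\hat H^n}$ to an invariant function $\zeta_1$ on $\hat H_1^n$. The function $\zeta_1-\zeta$ on $\mathbb G^n$ vanishes on all tuples which are conjugate into the diagonal $\hat H$.

By Lemma 7.1 and the slice theorem [Lun1], there is $P\in\mathcal O(\mathbf F)^{\mathbb G}$ with $P(\mathrm{pr})\ne0$, such that every point with $P\ne0$ has stabilizer conjugate into $\hat H$. Rescaling the summands of $\mathbf F$ does not change stabilizers, so we may take $P$ homogeneous in each summand. By the Nullstellensatz, for some $k$ there is an identity on $\mathbb G^n\times\mathbf F$ of the form
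$$(\zeta_1-\zeta)(\underline g)^k\,P(x)^k=\sum_j\langle b_j(\underline g,x),\,g_jx-x\rangle.\tag{8.1}$$
We may take the maps $b_j$ to $\mathbf F^*$ to be equivariant and homogeneous. Reduce (8.1) modulo $\ell$.

The spaces $\mathcal E(V\boxtimes V')=\mathrm{Hom}(\mathcal H_{V^*},\mathcal K_{V'})$ form a system of $W_F^I$-modules for $\mathbb G$, compatible with fusion. Let $m=k\deg P$. The maps $\tilde{\mathsf T}^r_{\underline\mu}$, for $\underline\mu\in\Pi^m$, form a $W_F^m$-invariant element of $\mathcal E(\mathbf F^{\boxtimes m})$. Let $e$ be its symmetrization.

Every invariant function on $\mathbb G^n\times\mathbf F$ of degree $m$ in $x$ can be written as
$$\big\langle\xi,\ (g_1,\dots,g_n,1)v\otimes x^{\otimes m}\big\rangle,$$
with $v$ an invariant vector in a representation of $\mathbb G^{n+1}$ and $\xi$ an invariant form. We attach to it an element of $\mathcal E(1)$: starting from $e$, create $v$, apply $(\tau_1,\dots,\tau_n,1)$, and annihilate all legs with $\xi$. By Lafforgue's argument [Laf, §10], [FS, VIII.4], this element depends only on the function, and linearly.

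Apply this to (8.1). For $\langle b_j,g_jx\rangle$, the factor $g_j$ amounts to creating $\mathbf F\boxtimes\mathbf F^*$, applying $\tau_j$ to the first leg, and contracting the second with a leg of $e$. By the triangle identity, this is the action of $\tau_j$ on that leg of $e$, which is trivial. So the right side gives $0$.

By Theorem 7.3 ii), the left side gives $\mathrm{ad}(z)^k\tilde{\mathsf T}_\emptyset^{r\chi_1}$. Here $\chi_1$ is obtained by writing $P^k$ as a sum of functions $\xi(x^{\otimes m}v)$ and summing the $\chi(\xi,v)$. By Proposition 5.2, $\chi_1(\kappa)=P(\mathrm{pr})^k\neq0$. ∎

### 8.2. Cuspidal functions

The following lemma is of a kind studied in [VW]. We include the argument.

**Lemma 8.2.** *For almost all $\ell$, an element of $\bar C(H)$ whose strongly regular orbital integrals vanish is zero.*

*Proof.* By localization on the adjoint quotient and Harish-Chandra descent, it suffices to treat germs at $0$ on the Lie algebras of centralizers of semisimple elements. There are finitely many of these up to isomorphism.

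The space of germs is spanned by integer-valued functions $f_{\mathcal O}$, one for each nilpotent orbit, independent of $\ell$. Shalika germs are linearly independent. So there are regular elements $X_j$ near $0$ such that the rational matrix $(O_{X_j}(f_{\mathcal O}))$ is invertible. By homogeneity of germs, replacing all $X_j$ by $p^{2i}X_j$ multiplies its determinant by a power of $p$. It suffices to take $\ell$ prime to this determinant. ∎

A function is *cuspidal* if its non-elliptic regular orbital integrals vanish. The Bernstein center preserves this property. The transfer of a cuspidal function can be represented by a cuspidal function whose orbital integrals are constant on stable classes [Art], [MW, I.4]. We always choose it in this way.

**Proposition 8.3.** *Let $f\in C_c^\infty(G_b(F))$ be cuspidal, and let $z,k$ be as in Proposition 8.1. Then all regular orbital integrals of*
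$$\sum_{j=0}^k(-1)^j\binom kj\,\eta^*(z)^{k-j}*(z^j*f)^H\tag{8.2}$$
*vanish.*

*Proof.* We may assume that $f$ takes values in $\bar{\mathbb Q}$. The action of $z$ is defined over $\bar{\mathbb Q}$ and independent of $\ell$ [Sch2], and the construction of [FS] is integral. So, for almost all $\ell$, it reduces to the action in §2.

Let $M$ be a proper Levi subgroup of $H$. Choose a central cocharacter $\omega$ of $\hat M$ which is not central in $\hat G$. Let $j$ be the dimension of the $\omega$-positive part of $\hat{\mathfrak g}$, and let $z_M$ be the trace of a fixed Frobenius on $\wedge^j\hat{\mathfrak g}$.

For any inner form $M'$ of $M$, the space $\bar C(M')$ is graded by the valuation of the character dual to $\omega$. The operator $z_M$ has a top component of positive degree. This component is the excursion operator of a character of $\hat M$, hence is invertible. So every monic polynomial in $z_M$ acts injectively on $\bar C(M')$.

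On the other hand, a cuspidal function has non-zero trace on only finitely many orbits of irreducible representations under unramified twists, and $z_M$ is constant on these orbits. By Kazhdan's density theorem, some monic polynomial in $z_M$ kills $f$ modulo commutators. This relation persists for almost all $\ell$.

Apply Proposition 8.1 to $z$ and to the finitely many $z_M$. Choose an adapted $r$ which is divisible by all the resulting $\chi_1$, and satisfies $r(\kappa)\ne0$. Put $h=\tilde{\mathsf T}^r_\emptyset f$. By Theorem 7.3 iii) and Proposition 8.1, $h$ is killed by a monic polynomial in each $z_M$.

By [FS, IX.7], the action of excursion operators on a non-basic stratum, and their action on constant terms, factor through the corresponding Levi subgroup. Lemma 2.1 and the injectivity above now show that $h$ lies in the basic part of $\mathcal K_\emptyset$. They also show that its component $h_1\in\bar C(H)$ has vanishing constant terms. So the non-elliptic orbital integrals of $h_1$ vanish.

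An elliptic stable class in $H(F)$ with centralizer $J$ contains $|H^1(F,J)|/|H^1(F,H)|$ conjugacy classes. By Theorem 7.3 iv) and Lemma 8.2,
$$h_1=\frac{(r\chi_0)(\kappa)}{|H^1(F,H)|}\,f^H\quad\text{in }\bar C(H).$$
The same holds for each $z^j*f$, with the same $r$. By Proposition 8.1, the function (8.2) is zero in $\bar C(H)$. This holds for almost all $\ell$, so its orbital integrals vanish. ∎

### 8.3. Conclusion

We use the following facts. Transfer exists [Wal, Ngô]. By [Art, Thms. 6.1, 6.2] and [MW]:

- the transfer of a stable elliptic tempered character of an elliptic $H$ is an elliptic tempered virtual character;
- such a virtual character is determined by its values on cuspidal functions;
- a function has vanishing stable orbital integrals if it is killed by all characters induced from stable elliptic tempered characters of Levi subgroups.

By [Han], the ring $\mathcal Z^{\rm spec}(H)$ preserves stability. So each stable virtual character is a sum of stable virtual characters having a single parameter.

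Let $H$ be elliptic, and let $\Theta_H$ be stable, elliptic and tempered with parameter $\varphi_H$. Let $\Theta$ be its transfer. Apply $\Theta_H$ to (8.2). This shows that
$$(z-z(\eta\circ\varphi_H))^k\,\Theta$$
vanishes on cuspidal functions, and hence vanishes. Irreducible characters are linearly independent eigenvectors of $z$, and the functions $z$ separate semisimple parameters. So every constituent of $\Theta$ has parameter $\eta\circ\varphi_H$.

This conclusion does not need our standing assumptions. If $G_{\rm der}$ is not simply connected, pass to a $z$-extension. Its center is still connected, and inflation commutes with transfer and with parameters [FS, IX.6]. A factor violating (M) is a common direct factor of $G_b$ and $H$, on which transfer is the identity.

Now let $H$ be arbitrary. A Levi subgroup $M_H$ of $H$ is an elliptic endoscopic group of a Levi subgroup $M$ of $G$, and $M$ has connected center. Transfer commutes with parabolic induction, and is zero if $M$ does not transfer to $G_b$. Parameters also commute with parabolic induction [FS, IX.7]. So part ii) holds for every $\Theta_H$ which is induced from a stable elliptic tempered character with a single parameter. For such $\Theta_H$, and all $z\in\mathcal Z^{\rm spec}(G)$,
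$$\Theta_H\big((z*f)^H\big)=z(\eta\circ\varphi_H)\,\Theta_H(f^H)=\Theta_H\big(\eta^*(z)*f^H\big).$$
This proves part i). By i), the transfer of any stable virtual character with parameter $\varphi_H$ is an eigenvector of $\mathcal Z^{\rm spec}(G)$ with eigenvalue $\eta\circ\varphi_H$. This proves part ii). ∎

## References

[Art] J. Arthur, *On local character relations*, Selecta Math. 2 (1996).

[BHN] A. Bertoloni Meli, L. Hamann, K. H. Nguyen, *Compatibility of the Fargues–Scholze correspondence for unitary groups*, Math. Ann. (2024).

[BKV] A. Bouthier, D. Kazhdan, Y. Varshavsky, *Perverse sheaves on infinite-dimensional stacks, and affine Springer theory*, Adv. Math. (2022).

[Chi] J. Chi, *Geometry of Kottwitz–Viehmann varieties*, J. Inst. Math. Jussieu (2022), arXiv:1805.08770.

[CF] S. Cotner, T. Feng, *Local Langlands functoriality for Yu's supercuspidals II: Fargues–Scholze's parametrization*, arXiv:2609.16387.

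[DHKZ] P. Daniels, P. van Hoften, D. Kim, M. Zhang, *Igusa stacks and the cohomology of Shimura varieties II*, arXiv:2603.24921.

[FS] L. Fargues, P. Scholze, *Geometrization of the local Langlands correspondence*, arXiv:2102.13459.

[Fon] H. L. Fong, *Higgs bundles on the Fargues–Fontaine curve*, arXiv:2606.06092.

[FN] E. Frenkel, B. C. Ngô, *Geometrization of trace formulas*, Bull. Math. Sci. 1 (2011).

[Fu] C. Fu, *Stability of elliptic Fargues–Scholze L-packets*, arXiv:2501.00652.

[GHW] D. Gulotta, D. Hansen, J. Weinstein, *An enhanced six-functor formalism for diamonds and v-stacks*, preprint (2022).

[Hai] T. Haines, *The stable Bernstein center and test functions for Shimura varieties*, arXiv:1304.6293.

[HR1] T. Haines, T. Richarz, *The test function conjecture for parahoric local models*, J. Amer. Math. Soc. 34 (2021).

[HR2] T. Haines, T. Richarz, *The test function conjecture for local models of Weil-restricted groups*, Compos. Math. 156 (2020).

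[Hal] T. Hales, *A simple definition of transfer factors for unramified groups*, Contemp. Math. 145 (1993).

[Han] D. Hansen, *Excursion operators and the stable Bernstein center* (2026).

[HKW] D. Hansen, T. Kaletha, J. Weinstein, *On the Kottwitz conjecture for local shtuka spaces*, Forum Math. Pi 10 (2022).

[Kal] T. Kaletha, *Supercuspidal L-packets via isocrystals*, Amer. J. Math. 136 (2014).

[KV] D. Kazhdan, Y. Varshavsky, *Endoscopic decomposition of elliptic Fargues–Scholze L-packets*, arXiv:2503.00621.

[Kot] R. Kottwitz, *Transfer factors for Lie algebras*, Represent. Theory 3 (1999).

[Laf] V. Lafforgue, *Chtoucas pour les groupes réductifs et paramétrisation de Langlands globale*, J. Amer. Math. Soc. 31 (2018).

[LS] R. Langlands, D. Shelstad, *On the definition of transfer factors*, Math. Ann. 278 (1987).

[Lun1] D. Luna, *Slices étales*, Mém. Soc. Math. France 33 (1973).

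[Lun2] D. Luna, *Adhérences d'orbite et invariants*, Invent. Math. 29 (1975).

[MW] C. Mœglin, J.-L. Waldspurger, *Stabilisation de la formule des traces tordue*, Progr. Math. 316–317 (2016).

[Ngô] B. C. Ngô, *Le lemme fondamental pour les algèbres de Lie*, Publ. Math. IHÉS 111 (2010).

[Sch1] P. Scholze, *Étale cohomology of diamonds*, arXiv:1709.07343.

[Sch2] P. Scholze, *Geometrization of the local Langlands correspondence, motivically*, arXiv:2501.07944.

[SS] P. Scholze, S. W. Shin, *On the cohomology of compact unitary group Shimura varieties at ramified split places*, J. Amer. Math. Soc. 26 (2013).

[SW] P. Scholze, J. Weinstein, *Berkeley lectures on p-adic geometry*, Ann. of Math. Stud. 207 (2020).

[Ste] R. Steinberg, *Regular elements of semisimple algebraic groups*, Publ. Math. IHÉS 25 (1965).

[VW] M.-F. Vignéras, J.-L. Waldspurger, *Premiers réguliers de l'analyse harmonique mod ℓ d'un groupe réductif p-adique*, J. reine angew. Math. 535 (2001).

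[Wal] J.-L. Waldspurger, *Le lemme fondamental implique le transfert*, Compos. Math. 105 (1997).

[Wan] X. G. Wang, *Multiplicative Hitchin fibrations and the fundamental lemma*, arXiv:2402.19331.

[Yun] Z. Yun, *Towards a global Springer theory III: endoscopy and Langlands duality*, preprint (2009).
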